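\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}

\title{The Solymosi--Tao incidence theorem without the epsilon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solymosi and Tao proved that $m$ points and $n$ transverse $k$-dimensional varieties of bounded degree, subject to pseudoline axioms, have $O(m^{2/3+\eps}n^{2/3}+m+n)$ incidences. They conjectured that one can take $\eps=0$. We prove this for every $k$. This gives T\'oth's conjecture on $k$-flats and the sharp Szemer\'edi--Trotter theorem over the quaternions. The proof works over $\C$ and allows singular varieties of arbitrary degree. We also prove an $\eps$-free bound for hypersurfaces in $\C^d$, which includes the Pach--Sharir bound for complex plane curves. In place of a cell decomposition we use a vector configuration in which the points of each variety, with few exceptions, have small rank.
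\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a set of $m$ points, let $L$ be a set of $n$ varieties, and write $I(P,L)=\{(p,\ell)\in P\times L:p\in\ell\}$. Solymosi and Tao \cite[Theorem 2.1]{ST} considered sets $\I\subset I(P,L)$ in $\R^d$ that satisfy the following axioms for some $C_0\ge1$.
\begin{enumerate}
\item[(i)] Each $\ell\in L$ is the set of real points of an irreducible complex variety of dimension $k$ and degree at most $C_0$.
\item[(ii)] Two distinct varieties are $\I$-incident to at most $C_0$ common points.
\item[(iii)] Two distinct points are $\I$-incident to at most $C_0$ common varieties.
\item[(iv)] If $(p,\ell)\in\I$, then $p$ is a smooth point of $\ell$, with a $k$-dimensional real tangent space $T_p\ell$.
\item[(v)] If $(p,\ell),(p,\ell')\in\I$ and $\ell\ne\ell'$, then $T_p\ell$ and $T_p\ell'$ meet only at $p$.
\end{enumerate}
They proved that for every $\eps>0$,
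\[
|\I|\le A_{k,\eps,C_0}\,m^{2/3+\eps}n^{2/3}+\tfrac32m+\tfrac32n,
\]
and conjectured that one can take $\eps=0$ \cite[Section 5]{ST}. For flats this had been conjectured by T\'oth \cite[Conjecture 3]{Toth}. We prove the conjecture.

\begin{theorem}\label{thm:ST}
Let $k\ge1$. Under axioms \textup{(i), (iii), (iv)} and \textup{(v)},
\[
|\I|\le 40\,C_0\,(20k)^k\,m^{2/3}n^{2/3}+m+n .
\]
\end{theorem}

For each fixed $k$ and $C_0$ this is sharp up to a constant factor (Remark \ref{rem:sharp}).

\subsection*{Previous results}
The case $k=1$ is classical: see Szemer\'edi and Trotter \cite{SzT}, Sz\'ekely \cite{Sze}, and Pach and Sharir \cite{PS}. For $k=2$, T\'oth \cite{Toth} proved the $\eps$-free bound for complex lines in $\C^2$. Zahl \cite{Zahl} proved it for transverse surfaces in $\R^4$ when $m\le n$, and for complex lines and complex unit circles without that restriction.

Do and Sheffer \cite{DS} generalized the Solymosi--Tao theorem, retaining the $\eps$. Walsh \cite{Walsh} obtained $\eps$-free bounds for real hypersurfaces in every dimension, where the exponents are larger if $d\ge3$. Recently Lewko \cite{Lewko} proved a Szemer\'edi--Trotter theorem for lines over arbitrary fields; he reports a similar independent result of Miao and Xie. Le Quang-Ham \cite{Ham} extended it to two-parameter families of plane curves.

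To our knowledge, Theorem \ref{thm:ST} was open for every $k\ge3$, even for flats, and was not known in the full range of $m,n$ for $k=2$.

\subsection*{More general statements}
We deduce Theorem \ref{thm:ST} from a result over $\C$ that needs neither smoothness nor bounded degree. Let $C_p\ell$ be the tangent cone of $\ell$ at $p$, with its vertex at the origin. At a smooth point this is the tangent space, regarded as a vector space.

\begin{theorem}\label{thm:main}
Let $k\ge1$ and $h,s\ge2$ be integers, and let $\lambda\ge1$. Let $P\subset\C^D$ have $m$ points, let $L$ be a finite set of irreducible $k$-dimensional varieties in $\C^D$, and put $\Delta=\sum_{\ell\in L}\deg\ell$. Suppose that $\I\subset I(P,L)$ satisfies the following.
\begin{enumerate}
\item[(A)] Any $s$ distinct points are $\I$-incident to at most $\lambda$ common varieties.
\item[(B)] If $\ell_1,\dots,\ell_h$ are distinct and $\I$-incident to $p$, then the Zariski closure of $C_p\ell_1+\dots+C_p\ell_h$ has dimension $hk$.
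\end{enumerate}
Then, with $\alpha=1/(hs-h+1)$,
\[
|\I|\le 10s\,(5h^2k)^k\bigl(\lambda^{\alpha}m^{s\alpha}\Delta^{1-\alpha}+\Delta\bigr)+(h-1)m .
\]
\end{theorem}

At smooth points, (B) says that any $h$ of the tangent spaces are linearly independent. For $h=2$ it is ordinary transversality, and the main term has the Pach--Sharir form $m^{s/(2s-1)}\Delta^{(2s-2)/(2s-1)}$.

For hypersurfaces the method requires no transversality.

\begin{theorem}\label{thm:hyp}
Let $d,s\ge2$ and $\lambda\ge1$ be integers. Let $P\subset\C^d$ have $m$ points, and let $L$ be a finite set of hypersurfaces in $\C^d$ whose degrees sum to $\Delta$. If any $s$ distinct points of $P$ lie on at most $\lambda$ common members of $L$, then
\[
|I(P,L)|\le C_{d,s,\lambda}\Bigl(m^{\frac{s(d-1)}{ds-1}}\Delta^{\frac{d(s-1)}{ds-1}}+\Delta\Bigr)+\lambda m .
\]
\end{theorem}

For real points this bound is due to Walsh \cite{Walsh}. Over $\C$ it was known with an additional factor $m^\eps$ for plane curves of bounded degree, by Sheffer, Szab\'o and Zahl \cite{SSZ}, and for hyperplanes, by Do and Sheffer \cite{DS}.

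The following consequences were obtained in \cite{ST} with an $\eps$ loss.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] Let $L$ be a set of $n$ affine $k$-flats in $\R^d$, any two of which share at most one point. Then $L$ has $O_k(m^{2/3}n^{2/3}+m+n)$ incidences with any $m$ points. For $r\ge2$, at most $O_k(n^2/r^3+n/r)$ points lie on $r$ or more of the flats.
\item[(b)] Any $m$ points and $n$ lines in the quaternionic plane $\mathbb H^2$ have $O(m^{2/3}n^{2/3}+m+n)$ incidences.
\item[(c)] Let $\mathcal A\subset GL_k(\R)$ and $V,W\subset\R^k$ have $r$ elements each, and suppose that $A-B$ is invertible for all distinct $A,B\in\mathcal A$. Then $|V+W|+|\mathcal AW|\ge c_kr^{5/4}$ for some $c_k>0$.
\end{enumerate}
\end{corollary}

\subsection*{The method}
Take $h=2$. A partitioning proof would split $P$ into about $R$ equal cells so that each variety meets $O(R^{1/2})$ of them. We prove a linear version of this statement. We assign a vector $v_p$ to each point so that every $S\subset P$ has rank at least a constant times $R|S|/m$. After at most one incidence at each point is deleted, the points of each $\ell$ have rank $O(R^{1/2}\deg\ell)$.

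Section \ref{sec:rank} shows that such vectors suffice. It uses radial isotropic position, due to Barthe \cite{Barthe} and Forster \cite{Forster}, and a trace inequality as in the rank bounds for design matrices of \cite{BDWY,DSW}.

Section \ref{sec:vectors} constructs $v_p$ by evaluating polynomials whose degree depends on $p$. Many degrees may occur, and estimating them separately would lose a power of $\log m$. Section \ref{sec:local} treats all degrees at once, by assigning a handicap to the order of vanishing at each point. Handicaps were introduced for the joints problem by Yu and Zhao \cite{YZ} and developed for varieties by Tidor, Yu and Zhao \cite{TYZ}. Here we add a tolerance that depends on the point, and control it with a theorem on symbolic powers.

\subsection*{Notation and quoted results}
For real $t$, let $\Pi_t$ be the space of polynomials on $\C^d$ of degree at most $t$; it is zero if $t<0$. For any $X\subset\C^d$ put $H_X(t)=\dim(\Pi_t|_X)$, and let $\cl_t(X)$ be the common zero set of the members of $\Pi_t$ that vanish on $X$. Equivalently, $q\in\cl_t(X)$ when evaluation at $q$, as a functional on $\Pi_t$, is a linear combination of evaluations at points of $X$.

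For $f\ne0$, let $\ini_pf$ be the lowest nonzero homogeneous part of $x\mapsto f(p+x)$, and let $\ord_pf$ be its degree. Put $\ord_p0=\infty$. For $p\in X$, the tangent cone $C_pX$ is the common zero set of the forms $\ini_pf$, where $f\neq0$ vanishes on $X$.

We use the standard fact that an irreducible $k$-dimensional variety $\ell$ satisfies
\begin{equation}\label{eq:hilb}
H_\ell(t)=(1+o(1))\deg\ell\cdot t^k/k!\qquad(t\to\infty),
\end{equation}
and the following two theorems.

\smallskip\noindent
\textbf{Ein--Lazarsfeld--Smith theorem} \cite[Theorem A]{ELS}. \emph{Let $Z$ be an algebraic subset of a complex affine space, all of whose components have codimension at most $e$, and let $J$ be its radical ideal. A polynomial that vanishes to order at least $er$ at a general point of each component of $Z$ belongs to $J^r$.}

\smallskip\noindent
\textbf{KKM lemma} \cite{KKM}. \emph{Let $P$ be a finite nonempty set, let $c>0$, and let $X_p$, $p\in P$, be closed subsets of the simplex $\{w\in\R_{\ge0}^P:\sum_pw_p=c\}$. If every $w$ in the simplex lies in some $X_p$ with $w_p>0$, then $\bigcap_pX_p\ne\emptyset$.}

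\smallskip
Throughout the proofs we may assume that $P$ and $L$ are nonempty.

\section{From ranks to incidences}\label{sec:rank}

Given vectors $(v_p)_{p\in P}$ in a complex vector space, write $\rk S=\dim\operatorname{span}\{v_p:p\in S\}$. For $0<\rho\le1$, call the vectors \emph{$\rho$-spread} if $\rk S\ge\rho|S|$ for every $S\subset P$. In particular, they are then nonzero.

\begin{lemma}\label{lem:forster}
Suppose that $(v_p)$ is $\rho$-spread and spans $\C^r$. There is an invertible linear map $T$ such that the unit vectors $u_p=Tv_p/|Tv_p|$ satisfy
\[
\sum_{p\in P}|\langle x,u_p\rangle|^2\le\frac2\rho|x|^2\qquad(x\in\C^r).
\]
\end{lemma}

\begin{proof}
On positive definite Hermitian matrices consider
\[
\Phi(G)=\frac\rho2\sum_p\log(v_p^*Gv_p)+\tr G-\log\det G .
\]
We claim that $\Phi$ attains its infimum. Take a sequence of matrices $G$ along which $\Phi$ tends to its infimum, and write $\mu_1\le\dots\le\mu_r$ for their eigenvalues. After passing to a subsequence, corresponding orthonormal eigenbases converge to a basis $e_1,\dots,e_r$.

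Let $i(p)$ be the largest $i$ with $\langle v_p,e_i\rangle\ne0$. Far along the sequence, $v_p^*Gv_p\ge c\mu_{i(p)}$ for all $p$ and a fixed $c>0$. The vectors with $i(p)\le i$ lie in an $i$-dimensional space, so there are at most $i/\rho$ of them. Put $y_i=\max(0,-\log\mu_i)$ and $y_{r+1}=0$. These numbers are nonincreasing in $i$, so
\[
\sum_py_{i(p)}=\sum_{i=1}^r(y_i-y_{i+1})\,|\{p:i(p)\le i\}|\le\frac1\rho\sum_{i=1}^ry_i .
\]
Hence, along the sequence,
\[
\Phi(G)\ge\sum_i\bigl(\mu_i-\log\mu_i-\tfrac12y_i\bigr)-O(1).
\]
Each summand is positive and tends to infinity as $\mu_i\to0$ or $\mu_i\to\infty$. The eigenvalues therefore stay in a compact subset of $(0,\infty)$, which proves the claim.

At a minimizer $G$ the derivative vanishes:
\[
\frac\rho2\sum_p\frac{v_pv_p^*}{v_p^*Gv_p}+\mathrm{Id}-G^{-1}=0 .
\]
Multiplying on both sides by $T=G^{1/2}$ gives $\frac\rho2\sum_pu_pu_p^*=\mathrm{Id}-G\le\mathrm{Id}$.
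\end{proof}

\begin{proposition}\label{prop:count}
Let $\I\subset P\times L$ satisfy \textup{(A)}, and put $\Delta=\sum_\ell\deg\ell$. Let $0<\theta<1$, $\kappa\ge1$ and $b\ge0$. Suppose that for every $\rho\in(0,1]$ there are $\rho$-spread vectors $(v_p)$ and a subset $\I'\subset\I$ with $|\I\setminus\I'|\le bm$ such that
\[
\rk\{p:(p,\ell)\in\I'\}\le\kappa\,(1+4\rho m)^\theta\deg\ell\qquad(\ell\in L).
\]
Then, with $\alpha=\theta/(s-1+\theta)$,
\[
|\I|\le5s\kappa\bigl(\lambda^\alpha m^{s\alpha}\Delta^{1-\alpha}+\Delta\bigr)+bm .
\]
\end{proposition}

\begin{proof}
Fix $\rho$, and put $P_\ell=\{p:(p,\ell)\in\I'\}$. Apply Lemma \ref{lem:forster} in the span of the $v_p$, and set $\omega_{pq}=|\langle u_p,u_q\rangle|^2$. Then
\begin{equation}\label{eq:omega}
0\le\omega_{pq}\le1,\qquad\sum_{q\in P}\omega_{pq}\le2/\rho .
\end{equation}
Call $(p,\ell)\in\I'$ \emph{light} if $\sum_{q\in P_\ell}\omega_{pq}\le s$, and \emph{heavy} otherwise.

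Let $Q$ be the set of points that form a light incidence with a given $\ell$, and let $M$ be the Gram matrix of $(u_p)_{p\in Q}$. By Cauchy--Schwarz applied to the eigenvalues of $M$,
\[
|Q|^2=(\tr M)^2\le\operatorname{rank}(M)\sum_{p,q\in Q}\omega_{pq}\le s|Q|\rk P_\ell .
\]
So the total number of light incidences is at most $s\kappa\Delta(1+4\rho m)^\theta$.

Suppose that $(p,\ell)$ is heavy. After any $i$ points are removed from $P_\ell$, the remaining weights $\omega_{pq}$ have sum greater than $s-i$. Consequently
\[
\sum_{\substack{q_1,\dots,q_{s-1}\in P_\ell\setminus\{p\}\\ \text{distinct}}}\omega_{pq_1}\cdots\omega_{pq_{s-1}}\ge(s-1)! .
\]
Sum this over the heavy incidences at a fixed $p$. By (A), each ordered tuple occurs at most $\lambda$ times. By \eqref{eq:omega}, the number of heavy incidences at $p$ is therefore at most
\[
\lambda(2/\rho)^{s-1}/(s-1)!\le2\lambda\rho^{1-s}.
\]
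If $\rho=1$, then \eqref{eq:omega} shows that there are no heavy incidences, since $s\ge2$.

Now define $\rho_0$ by $\rho_0^{s-1+\theta}=\lambda m^{1-\theta}/\Delta$, so that
\[
Z:=\lambda^\alpha m^{s\alpha}\Delta^{1-\alpha}=\Delta(\rho_0m)^\theta=\lambda m\rho_0^{1-s}.
\]
Take $\rho=\min(1,\rho_0)$. There are at most $s\kappa(\Delta+4Z)$ light incidences and at most $2Z$ heavy ones. Since $s\kappa\ge2$, the result follows.
\end{proof}

\section{Construction of the vectors}\label{sec:vectors}

We first need a growth estimate for Hilbert functions. Its proof uses the Dyson transform, as in the linear analogues of Kneser's theorem \cite{HLX,MZ}.

\begin{lemma}\label{lem:growth}
Let $t\ge1$ and let $S\subset\C^d$ be finite. If $p\in\cl_{2t}(S\setminus\{p\})$ for every $p\in S$, then $H_S(t)\le\frac34H_S(2t)$.
\end{lemma}

\begin{proof}
Assume that $S\ne\emptyset$, and work in the algebra of functions on $S$. Put $W=\Pi_t|_S$ and $W'=\Pi_{2t}|_S$. The hypothesis says that $W'$ contains no indicator function of a single point. Consider pairs of subspaces $(U,V)$ with
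\[
W\subset U,\qquad1\in V,\qquad UV\subset W',\qquad\dim U+\dim V=2\dim W .
\]
The pair $(W,W)$ qualifies. Choose a qualifying pair with $\dim V$ minimal, and note that $U\subset W'$.

If $e\in U$ vanishes nowhere, then $(U+eV,\ V\cap e^{-1}U)$ also qualifies. Minimality gives $eV\subset U$. Since $1\in U$, the nowhere vanishing elements span $U$. Hence $UV\subset U$.

Partition $S$ into classes $T_1,\dots,T_c$, with two points in the same class when no function in $V$ distinguishes them. Then $\dim V\le c$. The algebra generated by $V$ contains the indicator of each class, so $U=\bigoplus_iU|_{T_i}$. No class is a single point, because its indicator lies in $U\subset W'$. Since $U$ contains all affine functions, $\dim U|_{T_i}\ge2$ for each $i$. Thus $\dim V\le\frac12\dim U$, and $2\dim W\le\frac32\dim U\le\frac32\dim W'$.
\end{proof}

Fix a set $P\subset\C^d$ of $m$ points and a number $\rho\in(0,1]$, and put
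\[
R=1+4\rho m .
\]
Let $P_{-1}=P$. For $j=0,1,\dots$, choose $P_j$ to be a smallest set among those that maximize
\[
\rho|S|-H_S(2^j),\qquad S\subset P_{j-1}.
\]
Then
\begin{equation}\label{eq:coloop}
p\in\cl_{2^j}(P_j\setminus\{p\})\qquad(j\ge0,\ p\in P_j),
\end{equation}
since otherwise deleting $p$ would change the maximized quantity by $1-\rho\ge0$. In particular $P_j=\emptyset$ once $2^j\ge m$. So the \emph{layers} $S_j=P_{j-1}\setminus P_j$, $j\ge0$, partition $P$. Put
\[
t_p=2^j\quad(p\in S_j),\qquad a_j=H_{P_j}(2^j)\quad(j\ge-1).
\]

Let $E_j=\{f\in\Pi_{2^j}:f|_{P_j}=0\}$. For $p\in S_j$, let $v_p\in E_j^*$ be evaluation at $p$. We regard all the $v_p$ as vectors in $\bigoplus_jE_j^*$, and call $A\subset P$ \emph{independent} if $\rk A=|A|$.

\begin{lemma}\label{lem:vectors}
\begin{enumerate}
\item[(a)] For every $S\subset P$ we have $\rho|S|\le\rk S\le\sum_jH_{S\cap S_j}(2^j)$.
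\item[(b)] $\sum_{j\ge-1}a_j\le R$.
\item[(c)] If $A$ is independent and $p\in A$, there is $g_p\in\Pi_{t_p}$ such that $g_p(p)=1$ and $g_p(q)=0$ for all $q\in A\setminus\{p\}$ with $t_q\ge t_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Rank is additive over the layers. For $S\subset S_j$ it equals $H_{S\cup P_j}(2^j)-H_{P_j}(2^j)$. This is at most $H_S(2^j)$, and it is at least $\rho|S|$ because $P_j$ is a maximizer.

(b) We have $a_{-1}=H_P(1/2)=1$. For $j\ge0$, compare the maximizer $P_j$ with its subset $P_{j+1}$, and then apply Lemma \ref{lem:growth} using \eqref{eq:coloop}. This gives
\[
a_j\le\rho|S_{j+1}|+H_{P_{j+1}}(2^j)\le\rho|S_{j+1}|+\tfrac34a_{j+1}.
\]
Summing over $j\geq0$ yields $\sum_{j\ge0}a_j\le4\rho m$.

(c) Let $p\in S_j$. By independence, some $g_p\in E_j$ equals $1$ at $p$ and vanishes at the other points of $A\cap S_j$. It also vanishes on $P_j$, which contains every $q$ with $t_q>t_p$.
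\end{proof}

\section{Local spaces of polynomials}\label{sec:local}

Keep the notation of Section \ref{sec:vectors}. The following proposition is the main step.

\begin{proposition}\label{prop:local}
Let $N$ be a positive integer divisible by every $t_p$. There are subspaces $\Gamma_p\subset\Pi_N$, $p\in P$, with the following properties.
\begin{enumerate}
\item[(a)] Each $\Gamma_p$ is closed under partial differentiation.
\item[(b)] For every $X\subset\C^d$ and every independent $A\subset P\cap X$,
\[
\sum_{p\in A}\dim\bigl(\Gamma_p|_{C_pX}\bigr)\le H_X(5dN).
\]
\item[(c)] $\dim\Gamma_p\ge R^{-1}\dim\Pi_N$ for every $p\in P$.
\end{enumerate}
\end{proposition}

For (c) we need to compare orders of vanishing at different points.

\begin{lemma}\label{lem:els}
Let $N,r$ be positive integers, let $B\subset\C^d$ be finite and nonempty, and let $q\in\cl_{N/r}(B)$. Every nonzero $f\in\Pi_N$ satisfies
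\[
\min_{b\in B}\ord_bf\le\ord_qf+dr-1 .
\]
\end{lemma}

\begin{proof}
Suppose not. Some partial derivative $g$ of $f$, of order $\ord_qf$, satisfies $g(q)\ne0$. It has $\ord_bg\ge dr$ for all $b\in B$.

Let $Z\subset\C^{d+1}$ be the union of the lines $\C\cdot(1,b)$, $b\in B$. These lines have codimension $d$, and the ideal $J$ of $Z$ is homogeneous. The form $G(x_0,x)=x_0^Ng(x/x_0)$ vanishes to order at least $dr$ at every nonzero point of $Z$. By the Ein--Lazarsfeld--Smith theorem, $G\in J^r$.

Thus $G$ is a sum of products of $r$ homogeneous elements of $J$, where the degrees in each product sum to $N$. Each product has a factor of degree at most $N/r$. On setting $x_0=1$, that factor vanishes on $B$, and hence at $q$. So $g(q)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Put $K_q=2dN/t_q$, a positive integer. Given \emph{handicaps} $w\in\R^P$, define
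\begin{align*}
\varphi_q(f)&=\ord_qf-w_q,\\
\F_p(w)&=\{f\in\Pi_N\setminus\{0\}:\ \varphi_p(f)\le\varphi_q(f)+K_q-1\text{ for all }q\in P\},\\
\Gamma_p(w)&=\operatorname{span}\{\ini_pf:f\in\F_p(w)\}.
\end{align*}
The space $\Gamma_p(w)$ is graded, since it is spanned by homogeneous polynomials. We show that (a) and (b) hold for every $w$, and then choose $w$ so that (c) holds.

\medskip\noindent\emph{Step 1: property \textup{(a)}.}
Let $f\in\F_p(w)$, and let $\partial$ be a first-order partial derivative with $\partial(\ini_pf)\ne0$. Then $\ini_p(\partial f)=\partial(\ini_pf)$ and $\varphi_p(\partial f)=\varphi_p(f)-1$. Also $\varphi_q(\partial f)\ge\varphi_q(f)-1$ for every $q$. Hence $\partial f\in\F_p(w)$, and $\partial(\ini_pf)\in\Gamma_p(w)$.

\medskip\noindent\emph{Step 2: property \textup{(b)}.}
Let $\mathfrak m_p$ be the ideal of polynomials vanishing at $p$. We claim that the natural map
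\[
\Pi_{4dN}\longrightarrow\bigoplus_{p\in A}\C[x_1,\dots,x_d]/\mathfrak m_p^{K_p}
\]
is surjective. Take $g_p$ from Lemma \ref{lem:vectors}(c). The polynomials $g_p^{K_p}u$ with $\deg u<K_p$ have degree at most $2t_pK_p=4dN$. They realize every class modulo $\mathfrak m_p^{K_p}$, because $g_p(p)=1$. They vanish to order at least $K_p\ge K_q$ at each $q\in A\setminus\{p\}$ with $t_q\ge t_p$. We can therefore prescribe the classes one at a time, in nonincreasing order of $t_p$, without disturbing those already prescribed. This proves the claim.

In particular, for each $p\in A$ there is $e_p\in\Pi_{4dN}$ with $e_p(p)=1$ and $\ord_qe_p\ge K_q$ for \emph{all} $q\in A\setminus\{p\}$. For $f\in\F_p(w)$ it follows that
\begin{equation}\label{eq:strict}
\ini_p(e_pf)=\ini_pf,\qquad\varphi_q(e_pf)\ge\varphi_p(f)+1\quad(q\in A\setminus\{p\}).
\end{equation}

For each $p\in A$, choose $f_{p,i}\in\F_p(w)$ so that the forms $\ini_pf_{p,i}$ restrict to a basis of $\Gamma_p(w)|_{C_pX}$. The products $e_pf_{p,i}$ lie in $\Pi_{5dN}$. It suffices to show that their restrictions to $X$ are linearly independent.

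Suppose that $F=\sum_{q,i}c_{q,i}e_qf_{q,i}$ vanishes on $X$, with some $c_{q,i}\ne0$. Let $\sigma$ be the minimum of $\varphi_q(f_{q,i})$ over the terms with $c_{q,i}\ne0$, and suppose that it is attained at a term with $q=p$. By \eqref{eq:strict}, all terms with $q\ne p$ vanish at $p$ to order greater than the integer $\sigma+w_p$. The terms with $q=p$ vanish to at least that order. So $\ord_pF\ge\sigma+w_p$, and the homogeneous part of $F(p+x)$ of that degree is
\[
\sum_{i:\ \varphi_p(f_{p,i})=\sigma}c_{p,i}\ini_pf_{p,i}.
\]
This form is not identically zero on $C_pX$, by the choice of the $f_{p,i}$. Hence it equals $\ini_pF$. As $F$ vanishes on $X$, this contradicts the definition of $C_pX$.

\medskip\noindent\emph{Step 3: for every $w$, some $p$ has $\dim\Gamma_p(w)\ge R^{-1}\dim\Pi_N$.}
Scan each layer $S_j$ in nonincreasing order of $w_q$. Keep a point if it is not in $\cl_{2^{j-1}}$ of the points of $S_j$ already kept. Call the resulting set $B_j$, and put $B=\bigcup_jB_j$. We have $|B_j|=H_{S_j}(2^{j-1})\le a_{j-1}$, so $|B|\le R$ by Lemma \ref{lem:vectors}(b).

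By construction, every $q\in S_j$ lies in $\cl_{t_q/2}(\{b\in B_j:w_b\ge w_q\})$. Apply Lemma \ref{lem:els} with $r=2N/t_q$. For each nonzero $f\in\Pi_N$, it gives $b\in B_j$ with $w_b\ge w_q$ and $\ord_bf\le\ord_qf+K_q-1$. Therefore
\begin{equation}\label{eq:net}
\min_{b\in B}\varphi_b(f)\le\varphi_q(f)+K_q-1\qquad(q\in P).
\end{equation}

For $\sigma\in\R$, let $V_\sigma$ be the space of $f\in\Pi_N$ with $\varphi_b(f)\ge\sigma$ for all $b\in B$. Define $V_{>\sigma}$ in the same way with strict inequalities. These spaces filter $\Pi_N$ with finitely many jumps, so
\[
\dim\Pi_N=\sum_\sigma\dim(V_\sigma/V_{>\sigma}).
\]
Map $f\in V_\sigma$ to the tuple, indexed by $b\in B$, of the homogeneous parts of $f(b+x)$ of degree $\sigma+w_b$. Such a part is zero if $\sigma+w_b$ is not a nonnegative integer. This linear map has kernel $V_{>\sigma}$.

If the $b$-component is nonzero, then it equals $\ini_bf$, and $b$ attains the minimum in \eqref{eq:net}. Thus $f\in\F_b(w)$. So the $b$-component always lies in the part of $\Gamma_b(w)$ of degree $\sigma+w_b$. Summing over $\sigma$ gives
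\[
\dim\Pi_N\le\sum_{b\in B}\dim\Gamma_b(w).
\]
Since $|B|\le R$, the assertion of this step follows.

\medskip\noindent\emph{Step 4: property \textup{(c)}.}
Let
\[
\Sigma=\Bigl\{w\in\R_{\ge0}^P:\sum_pw_p=m(2d+1)N\Bigr\},\qquad
X_p=\{w\in\Sigma:\dim\Gamma_p(w)\ge R^{-1}\dim\Pi_N\}.
\]
Whether a nonzero $f\in\Pi_N$ belongs to $\F_p(w)$ depends only on $w$ and on the vector $(\ord_qf)_q\in\{0,\dots,N\}^P$. For each of these finitely many vectors, failure to belong is an open condition on $w$. Hence $\F_p(w')\subset\F_p(w)$ for all $w'$ near $w$. It follows that $X_p$ is closed.

Let $w\in\Sigma$. By Step 3, $w\in X_p$ for some $p$, and in particular there is some $f\in\F_p(w)$. Choose $q$ with $w_q\ge(2d+1)N$. Since $K_q\le2dN$,
\[
-w_p\le\varphi_p(f)\le N-w_q+K_q-1<0 .
\]
So $w_p>0$. The KKM lemma now gives $w\in\bigcap_pX_p$, and we take $\Gamma_p=\Gamma_p(w)$.
\end{proof}

Transversality enters only through the next lemma.

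\begin{lemma}\label{lem:product}
Let $\Gamma$ be a finite-dimensional space of polynomials on $\C^d$ that is closed under partial differentiation. If $C_1,\dots,C_h\subset\C^d$ and $C_1+\dots+C_h$ is Zariski dense, then
\[
\dim\Gamma\le\prod_{i=1}^h\dim(\Gamma|_{C_i}).
\]
\end{lemma}

\begin{proof}
By Taylor's formula, $\Gamma$ is invariant under translations. Choose $Q_i\subset C_i$ with $|Q_i|=\dim(\Gamma|_{C_i})$ such that every member of $\Gamma$ vanishing on $Q_i$ vanishes on $C_i$. By translation invariance, for any $y\in\C^d$, a member of $\Gamma$ vanishing on $y+Q_i$ vanishes on $y+C_i$.

Suppose that $g\in\Gamma$ vanishes on $Q_1+\dots+Q_h$. Replacing the $Q_i$ by the $C_i$ one at a time, we find that $g$ vanishes on $C_1+\dots+C_h$, so $g=0$. Hence $\dim\Gamma\le|Q_1+\dots+Q_h|\le\prod_i|Q_i|$.
\end{proof}

\section{Transverse varieties}

\begin{proof}[Proof of Theorem \ref{thm:main}]
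Put $d=hk$. Choose a linear map $\pi:\C^D\to\C^d$ that is injective on $P$ and maps each of the finitely many sums in (B) to a Zariski dense set. A generic map has these properties. Indeed, the closure of each sum has a $d$-dimensional component, and it suffices that $\pi$ be injective on the tangent space at one smooth point of that component.

For $\ell\in L$ and $p\in\ell$ we have
\begin{equation}\label{eq:proj}
H_{\pi(\ell)}(t)\le H_\ell(t),\qquad\pi(C_p\ell)\subset C_{\pi(p)}\pi(\ell).
\end{equation}
The first statement follows by pulling back polynomials. For the second, let $F\ne0$ vanish on $\pi(\ell)$. Then $(\ini_{\pi(p)}F)\circ\pi$ is either zero or equal to $\ini_p(F\circ\pi)$, and in both cases it vanishes on $C_p\ell$.

Fix $\rho\in(0,1]$. Apply Section \ref{sec:vectors} to $\pi(P)$, indexing its points by $P$. The resulting vectors are $\rho$-spread by Lemma \ref{lem:vectors}(a). By \eqref{eq:hilb}, we can choose a common multiple $N$ of the $t_p$ so large that
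\[
H_\ell(5dN)\le2\deg\ell\cdot(5dN)^k/k!\qquad(\ell\in L).
\]
Take the spaces $\Gamma_p$ from Proposition \ref{prop:local}. Let $\I'$ consist of those $(p,\ell)\in\I$ for which
\[
\dim\bigl(\Gamma_p|_{\pi(C_p\ell)}\bigr)\ge(\dim\Gamma_p)^{1/h}.
\]
By Lemma \ref{lem:product}, among any $h$ incidences of $\I$ at one point, at least one belongs to $\I'$. So $|\I\setminus\I'|\le(h-1)m$.

We have $\dim\Pi_N\ge N^d/d!$ and $d!\le h^{hk}(k!)^h$. Proposition \ref{prop:local}(c) therefore gives
\[
(\dim\Gamma_p)^{1/h}\ge\frac{N^k}{h^kk!\,R^{1/h}}.
\]
Let $A$ be an independent subset of $\{p:(p,\ell)\in\I'\}$. By \eqref{eq:proj} and Proposition \ref{prop:local}(b) with $X=\pi(\ell)$,
\[
|A|\,\frac{N^k}{h^kk!\,R^{1/h}}\le H_\ell(5dN)\le2\deg\ell\,\frac{(5dN)^k}{k!}.
\]
Thus
\[
\rk\{p:(p,\ell)\in\I'\}\le2(5h^2k)^kR^{1/h}\deg\ell .
\]
Proposition \ref{prop:count}, with $\theta=1/h$, $\kappa=2(5h^2k)^k$ and $b=h-1$, completes the proof.
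\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ST}]
Pass to the complex varieties of axiom (i). By (iv), at each incidence in $\I$ the complex tangent space is the complexification of the real one. So (v) gives (B) with $h=2$. Axiom (iii) gives (A) with $s=2$ and $\lambda=C_0$. Since $\Delta\le C_0n$, Theorem \ref{thm:main} yields
\[
|\I|\le20\,C_0(20k)^k\bigl(m^{2/3}n^{2/3}+n\bigr)+m .
\]
If $n\le m^2$, then $n\le m^{2/3}n^{2/3}$, and we are done.

If $n>m^2$, apply $x\le1+\binom x2$ to the number $x$ of incidences on each variety. By (iii),
\[
|\I|\le n+C_0\binom m2\le n+C_0m^{2/3}n^{2/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (a) the axioms hold with $C_0=1$ and $\I=I(P,L)$, which gives the incidence bound. If each of $m$ points lies on at least $r$ flats, then $(r-1)m\le40(20k)^km^{2/3}n^{2/3}+n$, which gives the second assertion.

Quaternionic lines are real $4$-flats in $\R^8$, and two of them share at most one point. So (b) follows from (a).

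For (c) we follow the argument of Elekes, as adapted in \cite{ST}. The $r^2$ flats $\{(x,A(x-v)):x\in\R^k\}$, with $A\in\mathcal A$ and $v\in V$, are distinct, and any two share at most one point. Each contains the $r$ points $(v+w,Aw)$, $w\in W$, of $(V+W)\times\mathcal AW$. By (a), $|V+W|\,|\mathcal AW|\ge c_k'r^{5/2}$ for some $c_k'>0$.
\end{proof}

\begin{remark}\label{rem:sharp}
Given points and lines in $\R^2$, map each point $p$ to $p\otimes e_1\in\R^2\otimes\R^k$, and each line $a+\R v$ to the $k$-flat $a\otimes e_1+v\otimes\R^k$. Incidences are preserved, and two of the flats share at most one point. The extremal examples for the Szemer\'edi--Trotter theorem therefore show that Theorem \ref{thm:ST} is sharp up to a constant factor.

The constant must grow with $k$. Represent the points of a projective plane of prime order $k$ by affinely independent points, and its lines by the $k$-flats they span. Then $m=n=k^2+k+1$ and there are $(k+1)m$ incidences. So the coefficient of $m^{2/3}n^{2/3}$ is at least of order $k^{1/3}$. We have not tried to optimize our upper bound for it.
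\end{remark}

\section{Hypersurfaces}

We use the same vectors, but bound their ranks directly. For every $X\subset\C^d$ and all positive integers $c,t$,
\begin{equation}\label{eq:doubling}
H_X(ct)\le c^dH_X(t).
\end{equation}
To see this, fix a graded monomial order. Then $H_X(t)$ counts the standard monomials of degree at most $t$, namely those that are not leading monomials of polynomials vanishing on $X$. A divisor of a standard monomial is standard. So replacing each exponent $\beta_i$ by $\lfloor\beta_i/c\rfloor$ maps the standard monomials of degree at most $ct$ to those of degree at most $t$, with fibres of size at most $c^d$.

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Fix $\rho\in(0,1]$ and apply Section \ref{sec:vectors} to $P$. Let $M$ be the least power of two with $M\ge\lambda+s$. For each $j$ with $2^j\ge4M$, put $T_j=2^{j-1}/M$, a positive even integer. Call an incidence $(p,\ell)$ with $p\in S_j$ \emph{bad} if
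\[
2^j\ge4M\qquad\text{and}\qquad p\notin\cl_{T_j}(P_{j-1}\setminus\ell).
\]

Each point has at most $\lambda$ bad incidences. Indeed, suppose that $p\in S_j$ has bad incidences with $\ell_0,\dots,\ell_\lambda$. For each $i$, choose $f_i\in\Pi_{T_j}$ that vanishes on $P_{j-1}\setminus\ell_i$ but not at $p$. The product of the $f_i$ vanishes on $P_{j-1}\setminus\bigcap_i\ell_i$. By hypothesis, $\bigcap_i\ell_i$ contains at most $s-2$ points of $P$ other than $p$. Multiplying by at most $s-2$ affine functions, we obtain a polynomial that vanishes on $P_{j-1}\setminus\{p\}$ but not at $p$. Its degree is at most $(\lambda+1)T_j+s-2\le MT_j=2^{j-1}$. This contradicts \eqref{eq:coloop}.

Let $\I'$ be the set of incidences that are not bad. Fix $\ell=\{F=0\}$, where $\deg F=\deg\ell=\delta$, and put $G_j=\{p\in S_j:(p,\ell)\in\I'\}$. Since $F$ vanishes on $G_j$,
\begin{equation}\label{eq:low}
H_{G_j}(2^j)\le\dim\Pi_{2^j}-\dim\Pi_{2^j-\delta}\le\delta(2^j+1)^{d-1}.
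\end{equation}

Now suppose that $2^j\ge4M$, and write $T=T_j$ and $Y=P_{j-1}\setminus\ell$. For $t\le T$ we have $G_j\subset\cl_t(Y)$, so $H_{G_j\cup Y}(t)=H_Y(t)$. The kernel of the restriction map $\Pi_t|_{G_j\cup Y}\to\Pi_t|_{G_j}$ contains the image of $F\cdot\Pi_{t-\delta}$. That image has dimension $H_Y(t-\delta)$, since $F$ vanishes nowhere on $Y$. Therefore
\[
H_{G_j}(t)\le H_Y(t)-H_Y(t-\delta)\qquad(0\le t\le T).
\]
Summing over these integers $t$, and using that Hilbert functions are nondecreasing, gives
\[
\frac T2\,H_{G_j}(T/2)\le\delta H_Y(T)\le\delta a_{j-1}.
\]
Since $2^j=4M\cdot T/2$, it follows from \eqref{eq:doubling} that
\begin{equation}\label{eq:high}
H_{G_j}(2^j)\le(4M)^{d+1}\delta\,2^{-j}a_{j-1}.
\end{equation}

Use \eqref{eq:low} when $2^j<4MR^{1/d}$ and \eqref{eq:high} otherwise. By Lemma \ref{lem:vectors}(a) and (b),
\[
\rk\{p:(p,\ell)\in\I'\}\le\sum_jH_{G_j}(2^j)=O_{d,s,\lambda}\bigl(\delta R^{1-1/d}\bigr).
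\]
Apply Proposition \ref{prop:count} with $\theta=1-1/d$ and $b=\lambda$. Then $\alpha=(d-1)/(ds-1)$, which gives the stated bound.
\end{proof}

\end{document}
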